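\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fr}{Fr}
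\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title{On the boundedness of $R$-equivalence on semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $R$-equivalence on a semisimple group, even on a spinor group in characteristic zero, is in general not generated by rational curves of bounded degree.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $H$ be a connected linear algebraic group over a field $E$ of characteristic zero. Two points of $H(E)$ are $R$-equivalent if they are joined by a chain of rational curves in $H$ defined over $E$. The class of the identity is a normal subgroup $RH(E)$. If we allow chains of any length, but only curves of degree at most $d$, we get a subgroup $R_dH(E)$. Thus
\[
R_1H(E)\subset R_2H(E)\subset\cdots,\qquad \bigcup_d R_dH(E)=RH(E). \tag{*}
\]
The boundedness problem asks whether this filtration is always stationary. We show that it is not (Theorem~\ref{main}). The counterexamples are a form of $(\Spin_5\times\Spin_{16})/\mu_2$ and a form of $\Spin_{21}$. The second group is absolutely almost simple and simply connected.

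\medskip

Three further statements come with this result. First, $RH(E)$ is in general not generated by the groups $RT(E)$, where $T$ runs through the subtori of $H$. Second, $R$-triviality is not a first-order condition, and the $R$-trivial elements cannot be parametrized by a variety over all field extensions (see Corollary~\ref{cor} for both). Third, the norm group of a product of two quadrics is in general not generated by norms from points of bounded degree. For a single quadric, points of degree at most two suffice by Knebusch's norm principle.

\medskip

The classical computations of $RH(E)$ all give boundedness. For tori it follows from the flasque resolutions of Colliot-Th\'el\`ene and Sansuc \cite{CTS}. For $H=\SL_1(D)$, the group $RH(E)$ is generated by the commutators of $D^\times$, by a theorem of Voskresenski\u\i\ \cite{Vo}. For an isotropic, absolutely almost simple, simply connected group it is generated by unipotent elements \cite{Gi2}. Merkurjev's formula for adjoint classical groups \cite{Me} and the formula of Chernousov and Merkurjev for spinor groups \cite{CM} involve field extensions of arbitrary degree, and do not decide the matter. We have not seen the general problem stated in print, and we know of no earlier counterexample among reductive groups.

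\medskip

The proof rests on the following observation. Let $t_1,\dots,t_4$ be $2$-independent elements of a field of characteristic $2$. Then the single element $y=\sum t_i\alpha_i^2$ determines all four $\alpha_i$. The isotropy of a second quadratic form, depending on $y$, can force $\alpha$ to lie on a K3 surface. By reduction modulo $2$, norms from a product of two quadrics then give zero-cycles on this surface. It remains to see that these zero-cycles are not generated by points of bounded degree, in the spirit of Mumford's theorem \cite{Mu}.

Two points need care. Inseparable residue extensions force us to count cycles modulo $2$ and to push them forward by Frobenius. After this, the differential forms used by Mumford detect nothing. We use instead the group $H^2(S,\Oh_S)$ of an ordinary K3 surface $S$, on which Frobenius is bijective, and we measure a zero-cycle by the order of nilpotence of its class.

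Several ideas are borrowed. Reduction to characteristic $p$ as a source of obstructions on rationally connected varieties is due to Koll\'ar \cite{Ko1}, and was applied to zero-cycles by Totaro \cite{To}. The degeneration of a rational curve to a chain is used as in \cite{Ko2}. The link between $R$-trivial elements and norm groups is due to Gille \cite{Gi1} and Merkurjev \cite{Me}. The action of zero-cycles on coherent cohomology in characteristic $p$ is due to Chatzistamatiou and R\"ulling \cite{CR}.

\subsection*{Organization of the paper}
Section~\ref{s:forms} introduces the quadratic forms and relates rational curves to norms. Section~\ref{s:sigma} constructs the zero-cycles in characteristic $2$. The main theorem is stated in Section~\ref{s:statement} and proved in Section~\ref{s:proof}, except for the case of spinor groups, which is treated in Section~\ref{s:spin}. Appendix~\ref{a:sp} deals with specialization of zero-cycles and Appendix~\ref{a:K3} with zero-cycles on K3 surfaces.

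\section*{Conventions}

We fix an algebraically closed field $k$ of characteristic zero and a valuation $v$ on $k$ extending the $2$-adic valuation of $\Q$. Its valuation ring is $O$. Its residue field $\kappa$ is algebraically closed of characteristic $2$, and its value group $\Gamma$ is divisible. A tilde denotes residue fields and reductions. A vector over a valued field is \emph{primitive} if its coordinates are integral and one of them is a unit. Field norms are written $\Nm$.

Every linear algebraic group $H$ comes with a fixed closed embedding in some $\SL_n$. A \emph{curve of degree at most $d$} over $E$ is an element $\gamma\in H(E(\tau))$ with entries $p_{ij}/p_0$, where $p_{ij},p_0\in E[\tau]$ have degree at most $d$ and $p_0(0)p_0(1)\neq0$. The group $R_dH(E)$ is generated by the elements $\gamma(0)^{-1}\gamma(1)$. Whether $(*)$ is stationary does not depend on the embedding.

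\section{Quadratic forms}\label{s:forms}

\begin{lemma}\label{surface}
There are $4\times4$ matrices $M_1,\dots,M_4$ with entries in $O\cap\overline{\Q}$ with the following properties. Put $M(\alpha)=\sum\alpha_iM_i$. The quartic $\Sh=\{\det M(\alpha)=0\}\subset\PP^3_O$ is smooth over $O$, and Frobenius is bijective on $H^2(S,\Oh_S)$, where $S$ is the special fibre.
\end{lemma}

\begin{proof}
It is enough to find the matrices over $\overline{\mathbb F}_2$ and lift them. The determinant hypersurface in $\PP^{15}$ is smooth outside the locus of rank at most $2$, which has codimension $4$. By Bertini's theorem its section by a general $\PP^3$ is smooth.

The group $H^2(S,\Oh_S)=H^3(\PP^3,\Oh(-4))$ is spanned by $(\alpha_1\alpha_2\alpha_3\alpha_4)^{-1}$. Frobenius sends this class to $\det M(\alpha)\cdot(\alpha_1\alpha_2\alpha_3\alpha_4)^{-2}$. So it is bijective if the coefficient of $\alpha_1\alpha_2\alpha_3\alpha_4$ in $\det M(\alpha)$ is non-zero. This is an open condition, and it holds for $M(\alpha)=\mathrm{diag}(\alpha_1,\dots,\alpha_4)$.
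\end{proof}

We fix such matrices. The linear map $O^4\otimes O^4\to O^4$ given by $\alpha\otimes\beta\mapsto M(\alpha)\beta$ is surjective, since $M(\alpha)$ is invertible for some $\alpha\in O^4$. Its kernel $W$ is free of rank $12$.

\begin{definition}\label{forms}
Let $K_0=k(t_1,\dots,t_4,s_1,\dots,s_4)$ and $K=K_0(x)$ be rational function fields. Put
\[
\varphi=\langle t_1,\dots,t_4\rangle,\qquad \varphi'=\langle s_1,\dots,s_4\rangle,\qquad \psi=(\varphi\otimes\varphi')|_{W\otimes K_0},
\]
and define quadratic forms over $K$, of dimensions $5$ and $16$, by
\[
q_1=\varphi\perp\langle-x\rangle,\qquad q_2=\psi\perp(-x)\varphi'.
\]
Let $X$ be the product of the projective quadrics $q_1=0$ and $q_2=0$.
\end{definition}

The form $\psi$ is anisotropic by Lemma~\ref{local} below, so all these forms are non-degenerate.

\begin{definition}
Let $E/K$ be a field extension and $e\geq1$. We write $N_e(E)$ for the subgroup of $E^\times$ generated by the squares and by the groups $\Nm_{L/E}(L^\times)$, where $[L:E]\leq e$ and $X(L)\neq\emptyset$.
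\end{definition}

For a finite extension $L/E$ we have
\begin{equation}\label{trans}
\Nm_{L/E}(N_e(L))\subset N_{e[L:E]}(E).
\end{equation}

\begin{lemma}\label{values}
Let $f\in E(\tau)^\times$ be a unit at $0$ and $1$, whose zeros and poles are closed points of degree at most $e$. Suppose that, up to squares and constants, $f$ is a product of values of $q_1$ and also a product of values of $q_2$. Then $f(1)/f(0)\in N_e(E)$.
\end{lemma}

\begin{proof}
Let $p$ be a closed point of the affine line and $\tau_p\in E(p)$ its coordinate. If $q_i$ is anisotropic over $E(p)$, then all its non-zero values over $E(\tau)$ have even order at $p$. Hence $X(E(p))\neq\emptyset$ whenever $\ord_pf$ is odd. Now use
\[
f(1)/f(0)=\prod_p\Nm_{E(p)/E}(1-\tau_p^{-1})^{\ord_pf}. \qedhere
\]
\end{proof}

\begin{definition}
Let $G=(\Spin(q_1)\times\Spin(q_2))/\mu_2$, with $\mu_2$ embedded diagonally. Let $\nu:G(E)\to E^\times/E^{\times2}$ be the connecting homomorphism.
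\end{definition}

Equivalently, $G$ is the quotient by the diagonal $\Gm$ of the group of pairs $(a_1,a_2)$ of elements of the even Clifford groups which have the same norm. By Hilbert's Theorem 90, every element of $G(E)$ comes from such a pair over $E$, and $\nu$ is the common norm. So $\nu(g)$ is the spinor norm of each of the two components of $g$ under the isogeny $G\to\SO(q_1)\times\SO(q_2)$.

\begin{proposition}\label{normR}
Let $E/K$ be a field extension.
\begin{enumerate}
\item We have $\nu(R_dG(E))\subset N_d(E)/E^{\times2}$.
\item If $q_1$ and $q_2$ are anisotropic over $E$, then $N_e(E)/E^{\times2}\subset\nu(RG(E))$ for all $e$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) A curve $\gamma$ of degree at most $d$ is a point of $G$ over the principal ideal domain $E[\tau,1/p_0]$. The associated $\mu_2$-torsor is given by a unit $f$ of this ring. Then $\nu(\gamma(0)^{-1}\gamma(1))=f(1)/f(0)$, and Lemma~\ref{values} applies.

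(2) Let $L/E$ be finite with $X(L)\ne\emptyset$ and let $c\in L^\times$. Put
\[
f=\Nm_{L(\tau)/E(\tau)}(1-\tau+\tau c).
\]
Both forms represent every element of $L(\tau)$, in particular $1$ and $1-\tau+\tau c$. Knebusch's norm principle \cite[VII.5.1]{Lam} says that the norm of a non-zero value over an extension of degree $n$ is a product of $n$ values. So $f$ is a product of an even number of values of $q_i$ over $E(\tau)$, for $i=1,2$. The corresponding products of vectors define $\gamma\in G(E(\tau))$ with $\nu(\gamma)=f$.

Since $q_i$ is anisotropic over $E$, every element of $\SO(q_i)(E(\tau))$ is regular at the rational points of the line. The same holds for $\gamma$, because $G$ is finite over $\SO(q_1)\times\SO(q_2)$. The element $\gamma(0)^{-1}\gamma(1)$ is $R$-trivial, and its image under $\nu$ is $f(1)/f(0)=\Nm_{L/E}(c)$.
\end{proof}

\section{The zero-cycle $\sigma(L,\alpha)$}\label{s:sigma}

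\begin{definition}
An \emph{admissible field} is an extension $F$ of $K_0$ with a valuation extending $v$, with value group $\Gamma$, such that the eight elements $t_i,s_j$ are units whose residues are $2$-independent in $\wt F$.
\end{definition}

The last condition means that the square-free monomials in these residues are linearly independent over $\wt F^2$. It is preserved by separable algebraic extensions and by purely transcendental extensions of $\wt F$. The field $K_0$ with the Gauss valuation is admissible. Since $\Gamma$ is divisible, a finite valued extension of an admissible field is admissible as soon as the residue extension is separable. We keep the names $t_i,s_j$ for the residues.

\begin{lemma}\label{local}
Let $L$ be admissible.
\begin{enumerate}
\item The forms $\varphi$, $\varphi'$ and $\varphi\otimes\varphi'$ take unit values on primitive vectors. In particular $\varphi$, $\varphi'$ and $\psi$ are anisotropic over $L$.
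\item Let $\alpha\in L^4$ be non-zero, and suppose that $\psi\perp(-\varphi(\alpha))\varphi'$ is isotropic. Then the reduction $\wt\alpha\in\PP^3(\wt L)$ lies on $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each of the families $(t_i)$, $(s_j)$ and $(t_is_j)$ is linearly independent over $\wt L^2$. This gives (1).

For (2) we may take $\alpha$ primitive. There are $\omega\in W\otimes L$ and $\beta\in L^4$, not both zero, with $\psi(\omega)=\varphi(\alpha)\varphi'(\beta)$. By (1) we have $\beta\neq0$. Scale so that $\beta$ is primitive. Then $\omega$ is primitive, again by (1). Reducing, we get
\[
\sum_{i,j}t_is_j(\wt\omega_{ij}-\wt\alpha_i\wt\beta_j)^2=0.
\]
So $\wt\alpha\otimes\wt\beta=\wt\omega$ lies in the reduction of $W$. This means that $M(\wt\alpha)\wt\beta=0$.
\end{proof}

Write $\alpha^{(2)}=(\alpha_1^2:\dots:\alpha_4^2)$. Over $\kappa$ this map induces the relative Frobenius $\Fr:S\to S'$, where $S'\subset\PP^3_\kappa$ is again a smooth quartic.

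\begin{definition}\label{defsigma}
Let $F$ be admissible, $L/F$ a finite extension and $\alpha\in\PP^3(L)$. We define
\[
\sigma(L,\alpha)=\spe(L,\alpha^{(2)})\bmod 2\ \in Z_0(\PP^3_{\wt F})/2,
\]
where $\spe$ is the specialization of Definition~\ref{defsp}.
\end{definition}

Explicitly, $\sigma(L,\alpha)=\sum_\fw\sigma_\fw$, where $\fw$ runs through the extensions of the valuation to $L$ and
\[
\sigma_\fw=\frac{[L_\fw:F^h]}{[\wt L_\fw:\wt F]}\;\bigl(\wt\alpha^{(2)}\bigr)_*[\Spec\wt L_\fw].
\]
Here $F^h$ and $L_\fw$ are the henselizations, and the coefficient is an integer.

\begin{lemma}\label{insep}
If $\wt L_\fw/\wt F$ is not separable, then $\sigma_\fw=0$.
\end{lemma}

\begin{proof}
The point $\wt\alpha^{(2)}$ is defined over the compositum $\wt F\wt L_\fw^2$. As $\wt L_\fw/\wt F$ is finite and not separable, $\wt L_\fw$ is a non-trivial purely inseparable extension of this compositum. So the push-forward has even multiplicity.
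\end{proof}

The next statement says that $\sigma(L,\alpha)$ is determined by $\varphi(\alpha)$.

\begin{proposition}\label{iota}
Let $F$ be admissible. There is a homomorphism
\[
\iota:Z_0(\mathbb G_{m,F})\longrightarrow Z_0(\PP^3_{\wt F})/2
\]
with the following property. Let $p$ be a closed point with coordinate $y\in F(p)^\times$. Let $L/F(p)$ be finite, and let $\alpha\in L^4$ be a non-zero vector with $\varphi(\alpha)=yc^2$ for some $c\in L$, possibly zero. Then
\[
\sigma(L,\alpha)=[L:F(p)]\,\iota(p).
\]
\end{proposition}

\begin{proof}
Put $E=F(p)$, and let $\fv$ be an extension of the valuation to $E$. Since $\Gamma$ is divisible, we can multiply $y$ by a square to get a $\fv$-unit $y_\fv$. Call $\fv$ \emph{good} if $\wt E_\fv/\wt F$ is separable and
\[
\wt y_\fv=\sum_it_ib_i^2\qquad\text{with } b_i\in\wt E_\fv.
\]
The $b_i$ are then unique, and the point $b\in\PP^3(\wt E_\fv)$ does not depend on the choice of $y_\fv$. Put
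\[
\iota_\fv=\frac{[E_\fv:F^h]}{[\wt E_\fv:\wt F]}\;\bigl(b^{(2)}\bigr)_*[\Spec\wt E_\fv]
\]
if $\fv$ is good, and $\iota_\fv=0$ otherwise. Let $\iota(p)=\sum_\fv\iota_\fv$. It suffices to show that
\begin{equation}\label{place}
\sigma_\fw=[L_\fw:E_\fv]\,\iota_\fv
\end{equation}
for each extension $\fw$ of $\fv$ to $L$.

Suppose first that $\wt L_\fw/\wt F$ is not separable. The left side vanishes by Lemma~\ref{insep}. If $\fv$ is good, then $\wt L_\fw/\wt E_\fv$ is not separable, so $[L_\fw:E_\fv]$ is even. Hence the right side vanishes whether or not $\fv$ is good.

Suppose now that $\wt L_\fw/\wt F$ is separable. Then $(L,\fw)$ is admissible, so $\varphi(\alpha)\neq0$ by Lemma~\ref{local}. Scale $\alpha$ so that $\varphi(\alpha)=y_\fv$. Then $\alpha$ is primitive and $\wt y_\fv=\sum t_i\wt\alpha_i^2$. This expression of $\wt y_\fv$ is unique over a separable closure of $\wt F$. By Galois theory the $\wt\alpha_i$ lie in $\wt E_\fv$. So $\fv$ is good with $b=\wt\alpha$, and \eqref{place} follows from the definitions.
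\end{proof}

\begin{proposition}\label{recip}
Let $F$ be admissible and $D$ an integral normal projective curve over $F$. Let $\alpha\in F(D)^4$ be such that $\varphi(\alpha)\ne0$ and $\psi\perp(-\varphi(\alpha))\varphi'$ is isotropic over $F(D)$. View $\alpha$ as a morphism $D\to\PP^3$. Then for every $c\in F(D)^\times$ the cycle
\[
\sum_{P\in D}\ord_P(c)\,\sigma(F(P),\alpha(P))
\]
lies in $Z_0(S'_{\wt F})/2$, and its class in $\CH_0(S'_{\wt F})/2$ is zero.
\end{proposition}

\begin{proof}
We may assume that $c$ is transcendental over $F$. For $\rho\in\Gamma$, the field $F(c)$ with the Gauss valuation $v_\rho$ of Appendix~\ref{a:sp} is admissible. Consider the cycle $\sigma(F(D),\alpha)$ relative to this field. The places with inseparable residue extension contribute zero, by Lemma~\ref{insep}. The other places contribute points of $S'$, by Lemma~\ref{local}(2). So Proposition~\ref{chain} applies with $a=\alpha^{(2)}$ and $T=S'_{\wt F}$.
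\end{proof}

\section{Statement of the main theorem}\label{s:statement}

The relative Hilbert scheme $\Hilb^m(\Sh/O)$ is smooth and projective over $O$, with connected fibres of dimension $2m$ \cite{Fo}. Note that $\Sh$ is defined over a discrete valuation ring contained in $O$.

\begin{definition}
For $n\geq1$, let $F_n$ be the function field of
\[
\mathcal Y_n=\PP^8_O\times_O\prod_{m=1}^n\Hilb^m(\Sh/O).
\]
We identify the function field of $\PP^8_O$ with $K_0$, using $t_i,s_j$ as affine coordinates. Put $\Omega=\bigcup_nF_n(x)$.
\end{definition}

So $\Omega$ is an extension of $K$. Let $w$ be one more variable, and consider the $21$-dimensional form
\[
q=q_1\perp wq_2
\]
over $K(w)$.

\begin{theorem}\label{main}
With the above notation, the following hold.
\begin{enumerate}
\item If $m\geq2$ is a power of $2$, then $N_{m-1}(\Omega)\neq N_{2m}(\Omega)$.
\item For every $d$, we have $R_dG(\Omega)\neq RG(\Omega)$.
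\item For every $d$, we have $R_d\Spin(q)(\Omega(w))\neq R\Spin(q)(\Omega(w))$.
\end{enumerate}
\end{theorem}

\begin{remark}
The field $\Omega$ has infinite transcendence degree over $k$. For each fixed $d$, the inequalities already hold over a finitely generated extension of $k$, since an $R$-trivial element is defined and $R$-trivial over such a subfield. We make no claim about a single finitely generated field and all $d$.
\end{remark}

\begin{corollary}\label{cor}
Let $(H,E)$ be $(G,\Omega)$ or $(\Spin(q),\Omega(w))$.
\begin{enumerate}
\item The groups $RT(E)$, for $T$ a subtorus of $H_E$, do not generate $RH(E)$.
\item Let $E^*$ be an ultrapower of $E$ along a non-principal ultrafilter on the natural numbers. Then $RH(E^*)$ is not definable in the field $E^*$, even with parameters. In particular it is not the image of $V(E^*)$ under any morphism of finite type $V\to H_{E^*}$.
\end{enumerate}
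\end{corollary}

\begin{proof}
(1) It suffices to consider maximal tori. If $P\to T$ is a flasque resolution, with $P$ quasi-trivial, then $RT(E)$ is the image of $P(E)$ \cite[Th\'eor\`eme 2]{CTS}. The Galois group acts on the characters of $T$ through one of the finitely many groups of automorphisms of the root datum. Fix a flasque resolution for each of them. Over an algebraic closure, $P\to H$ is then conjugate to one of finitely many homomorphisms $\Gm^r\to H$. An element $a\in P(E)$ is a unit of an \'etale algebra, and is joined to $1$ by the line $1-\tau+\tau a$. The image of this line in $H$ has degree at most some $d$ independent of $T$ and $a$. So all the groups $RT(E)$ lie in $R_dH(E)$.

(2) Let $C_d(E)$ be the set of products of at most $d$ generators of $R_dH(E)$ and their inverses. The sets $C_d$ are definable and increasing, and $RH(E^*)=\bigcup_dC_d(E^*)$. The field $E^*$ is $\aleph_1$-saturated. So if the union were definable, it would equal some $C_d(E^*)$. This would give $RH(E)\subset C_d(E^*)\cap H(E)=C_d(E)$, contradicting the theorem.
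\end{proof}

\section{Proof of the main theorem}\label{s:proof}

\subsection{Norm groups}

Fix a power of two $m\geq2$ and an integer $n\geq m$. Put $F=F_n$, and let $Y$ be the special fibre of $\mathcal Y_n$. As $\mathcal Y_n$ is smooth over $O$, its local ring at the generic point of $Y$ is a valuation ring of $F$ with value group $\Gamma$ and residue field $\kappa(Y)$. This makes $F$ admissible.

Pull back the universal subscheme of $\Hilb^m(\Sh/O)$ to this valuation ring. Its special fibre is a closed point $z$ of $S_{\kappa(Y)}$, which is separable of degree $m$. So its generic fibre is the spectrum of a field $L$ of degree $m$ over $F$, and the valuation extends uniquely to $L$. Let $\alpha\in L^4$ be homogeneous coordinates of the tautological point of $\Sh(L)$. By construction
\begin{equation}\label{generic}
\sigma(L,\alpha)=\Fr_*z.
\end{equation}
Put $y=\varphi(\alpha)$, which is non-zero by Lemma~\ref{local}, and
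\[
\lambda_m=\Nm_{L(x)/F(x)}\bigl(x(x-y)\bigr)\in F(x)^\times.
\]
We choose the coordinates $\alpha$ for $n=m$ and keep them for larger $n$, so that $\lambda_m\in\Omega$ does not depend on $n$.

\begin{lemma}\label{isnorm}
We have $\lambda_m\in N_{2m}(F(x))$.
\end{lemma}

\begin{proof}
Let $L'=L(x)(\sqrt{xy})$ and $r=y/\sqrt{xy}$, so that $y=xr^2$. Choose a non-zero $\beta\in L^4$ with $M(\alpha)\beta=0$. Then $\alpha\otimes\beta\in W\otimes L$ and $\psi(\alpha\otimes\beta)=y\varphi'(\beta)$. The vectors $(\alpha,r)$ and $(\alpha\otimes\beta,r\beta)$ are isotropic for $q_1$ and $q_2$. So $X(L')\neq\emptyset$. The field $L'$ has degree $2m$ over $F(x)$, and $\lambda_m$ is the norm of $x-\sqrt{xy}$.
\end{proof}

\begin{proposition}\label{notnorm}
We have $\lambda_m\notin N_{m-1}(F(x))$.
\end{proposition}

\begin{proof}
Suppose that
\begin{equation}\label{expr}
\lambda_m=f^2\prod_i\Nm_{L_i/F(x)}(c_i),\qquad [L_i:F(x)]<m,\quad X(L_i)\neq\emptyset.
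\end{equation}
Let $D_i$ be the normal projective curve over $F$ with function field $L_i$. It is finite over the $x$-line. Since $q_1$ is isotropic over $L_i$, there is $\alpha^i\in L_i^4$ with $\varphi(\alpha^i)=x$. Since $q_2$ is isotropic over $L_i$, Proposition~\ref{recip} applies to $(D_i,\alpha^i)$. For a closed point $P$ of $D_i$, write $\sigma(P)=\sigma(F(P),\alpha^i(P))$.

Suppose that $P$ lies over a point $p$ of $\Gm$. Choose $h\in L_i^\times$ such that $h\alpha^i$ is primitive at $P$. Then $\varphi(h\alpha^i)=xh^2$ and $x$ is a unit at $P$, so $h$ is regular at $P$. Evaluating at $P$ and applying Proposition~\ref{iota}, we get
\[
\sigma(P)=[F(P):F(p)]\,\iota(p).
\]
On the other hand, the divisor of $\lambda_m$ on $\Gm$ is $[L:F(y)]$ times the closed point defined by $y$. By Proposition~\ref{iota} and \eqref{generic}, its image under $\iota$ is $\Fr_*z$.

We now take divisors on $\Gm$ in \eqref{expr} and apply $\iota$. This gives
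\[
\Fr_*z=\sum_i\ \sum_{x(P)\neq0,\infty}\ord_P(c_i)\,\sigma(P)\qquad\text{in } Z_0(\PP^3_{\kappa(Y)})/2.
\]
Consider the remaining terms
\[
B=\sum_i\ \sum_{x(P)\in\{0,\infty\}}\ord_P(c_i)\,\sigma(P).
\]
By Proposition~\ref{recip}, the cycle $\Fr_*z+B$ is supported on $S'$ and has class zero. So $B$ is supported on $S'$ and
\[
\Fr_*z=B\qquad\text{in }\CH_0(S'_{\kappa(Y)})/2.
\]
A point of $D_i$ over $0$ or $\infty$ has degree less than $m$ over $F$. Specialization preserves degrees. Hence $B$ is a sum of closed points $Q_j$, each of degree less than $m$.

Let $u'$ generate $H^2(S',\Oh_{S'})$. By Lemma~\ref{surface}, the class $u=\Fr^*u'$ is non-zero. We use the action of zero-cycles from Theorem~\ref{action}. It factors through $\CH_0/2$, since $\kappa$ has characteristic $2$. So
\[
z^*u=\sum_jQ_j^*u'\qquad\text{in } H^2(Y,\Oh_Y).
\]
As $m$ is a power of $2$, Proposition~\ref{height}(1) gives
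\[
(z^*u)^m=\sum_j(Q_j^*u')^m=0.
\]
But $z^*u$ is the pullback of the class $z_m^*u$ of Proposition~\ref{height}(2) along the projection $Y\to\Hilb^m(S)$. This pullback is injective by the K\"unneth formula, so $(z^*u)^m\neq0$. This is a contradiction.
\end{proof}

\subsection{The group $G$}

\begin{proof}[Proof of Theorem~\ref{main}, (1) and (2)]
By Lemma~\ref{isnorm} we have $\lambda_m\in N_{2m}(\Omega)$. An expression of $\lambda_m$ as an element of $N_{m-1}(\Omega)$ would be defined over some $F_n(x)$, which Proposition~\ref{notnorm} excludes. This proves (1).

The forms $\varphi,\varphi',\psi$ are anisotropic over every $F_n$ by Lemma~\ref{local}. Comparing the parities of orders at $x=0$, we see that $q_1$ and $q_2$ are anisotropic over $\Omega$. By Proposition~\ref{normR}(2) there is
\begin{equation}\label{gm}
g_m\in RG(\Omega)\qquad\text{with}\qquad\nu(g_m)=\lambda_m.
\end{equation}
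By Proposition~\ref{normR}(1), the element $g_m$ is not in $R_dG(\Omega)$ for $d<m$. This proves (2).
\end{proof}

\section{Spinor groups}\label{s:spin}

We now deduce part (3) of Theorem~\ref{main}. Throughout this section, $E/K$ is an extension over which $q_1$ and $q_2$ are anisotropic. Let $V_1,V_2$ be the underlying $E$-vector spaces and $V=V_1\oplus V_2$. The form $q$ is anisotropic over $E(w)$. Note that $-1$ is a square in $E$.

For $h\in E(w)^\times$, define $\varepsilon_0(h)\in E^\times/E^{\times2}$ to be the leading coefficient of $h$ at $w=0$ if $\ord_0h$ is even, and $1$ if it is odd. Define $\varepsilon_\infty(h)$ in the same way at $w=\infty$.

Every $g\in\mathrm O(q)(E(w))$ preserves the lattices
\[
\Lambda=\{a:\ord_0q(a)\geq0\},\qquad\Lambda'=\{a:\ord_0q(a)\geq1\},
\]
and so induces an isometry of $\Lambda/\Lambda'=V_1$. Let $\nu'(g)\in E^\times/E^{\times2}$ be the spinor norm of this isometry. Then $\nu'$ is a homomorphism. For the reflection $r_a$ in a vector $a$ we have
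\begin{equation}\label{refl}
\nu'(r_a)=\varepsilon_0(q(a)).
\end{equation}
Indeed, we may assume that $\ord_0q(a)$ is $0$ or $1$. In the first case $r_a$ induces the reflection in the image of $a$, and in the second it induces the identity.

Since $\Spin(wq_2)=\Spin(q_2)$, there is a natural homomorphism $G\to\Spin(q)$ over $K(w)$. On $G(E)$, its composite with $\nu'$ is $\nu$.

\begin{lemma}\label{common}
Let $L/K$ be a field extension and $\theta\in L^\times$. If $b,b'\in L^\times$ are both represented by $q_1$ and by $\theta q_2$, then $b'/b\in N_4(L)$.
\end{lemma}

\begin{proof}
The representations give isotropic vectors $a,a'$ of $q_\theta=q_1\perp(-\theta)q_2$. Let $\langle\ ,\ \rangle$ be the polar form of $q_\theta$. Rational points are dense on an isotropic quadric, so there is an isotropic vector $a_0$ orthogonal to neither $a$ nor $a'$. Put $\ell=(1-\tau)a+\tau a'$. The vector
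\[
(a_1(\tau),a_2(\tau))=\langle a_0,\ell\rangle\,\ell-q_\theta(\ell)\,a_0
\]
is isotropic, has degree at most $2$, and is a non-zero multiple of $a$ at $\tau=0$ and of $a'$ at $\tau=1$. Apply Lemma~\ref{values} to $f=q_1(a_1(\tau))=\theta q_2(a_2(\tau))$.
\end{proof}

\begin{lemma}\label{edge}
Let $h_i=A_i+wB_i$ be finitely many non-zero elements of $E[w^{\pm1}]$, where $A_i$ and $B_i$ are values of $q_1$ and $q_2$ on vectors with coordinates in $E[w^{\pm1}]$. Suppose that $\prod h_i$ is a square in $E(w)$. Suppose also that the zeros in $\Gm$ of the non-zero elements among the $h_i,A_i,B_i$ have degree at most $e$. Then
\[
\prod_i\varepsilon_0(h_i)\,\varepsilon_\infty(h_i)\in N_{4e}(E).
\]
\end{lemma}

\begin{proof}
Let $p$ run through the zeros in the statement. Write $w_p\in E(p)$ for the coordinate of $p$ and $\Nm_p$ for the norm from $E(p)$ to $E$. Let $C_p$ be the set of elements of $E(p)^\times$ represented both by $q_1$ and by $w_pq_2$. Choose $b_p\in C_p$ if this set is non-empty, and put $b_p=1$ otherwise. By Lemma~\ref{common}, all elements of $C_p$ are congruent to $b_p$ modulo $N_4(E(p))$.

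We claim that each $h=A+wB$ in our list satisfies
\begin{equation}\label{single}
\varepsilon_0(h)\,\varepsilon_\infty(h)\equiv\prod_p\Nm_p(b_p)^{\ord_ph}\pmod{N_{4e}(E)}.
\end{equation}
The lemma follows on taking the product over $i$.

Fix non-zero values $c_1,c_2\in E$ of $q_1,q_2$. By anisotropy, $A$ and $B$ have even order at $0$ and at $\infty$, if they are non-zero. If $A\neq0$, let $A_0$ and $A_\infty$ be its leading coefficients at these two points. Then
\begin{equation}\label{roots}
\prod_p\Nm_p(w_pc_2)^{\ord_pA}\equiv A_0A_\infty\pmod{E^{\times2}}.
\end{equation}

Suppose that $B=0$. If $\ord_ph$ is odd, then $q_1$ is isotropic over $E(p)$, so $w_pc_2\in C_p$. Hence \eqref{single} follows from \eqref{roots} and \eqref{trans}. Suppose that $A=0$. If $\ord_ph$ is odd, then $c_1\in C_p$ for the same reason. As $\sum_p\deg(p)\ord_pB$ is even, both sides of \eqref{single} are trivial.

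Now let $AB\neq0$. Write $\partial_p$ for the tame symbol modulo squares, and $l(f)$ for the leading coefficient of $f$ with respect to a uniformizer at $p$. We show that
\begin{equation}\label{tame}
\partial_p(h,A)\equiv b_p^{\,\ord_ph}\,(w_pc_2)^{\ord_pA}\pmod{N_4(E(p))}.
\end{equation}
There are three cases, according to the behaviour of the forms over $E(p)$.
\begin{enumerate}
\item Both forms are isotropic. Then $N_4(E(p))=E(p)^\times$.
\item The form $q_1$ is anisotropic. Then $\ord_pA$ is even, $l(A)$ is a value of $q_1$, and $\partial_p(h,A)=l(A)^{\ord_ph}$. If $\ord_ph$ is odd, we need $l(A)\in C_p$. This is clear if $q_2$ is isotropic. Otherwise $\ord_p(wB)$ is even, so the leading terms of $A$ and $wB$ cancel, and $l(A)=-l(wB)$ is a value of $w_pq_2$.
\item The form $q_1$ is isotropic and $q_2$ is anisotropic. Then $\ord_p(wB)$ is even, and $l(wB)$ and $w_pc_2$ lie in $C_p$. The Steinberg relation for $A/h+wB/h=1$ gives
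\[
\partial_p(h,A)=\partial_p(hA,wB)=l(wB)^{\ord_ph+\ord_pA}.
\]
\end{enumerate}
This proves \eqref{tame}. Weil reciprocity for the symbol $(h,A)$, together with \eqref{tame}, \eqref{roots} and \eqref{trans}, gives
\[
\prod_p\Nm_p(b_p)^{\ord_ph}\equiv A_0^{\,1+\ord_0h}\,A_\infty^{\,1+\ord_\infty h}\pmod{N_{4e}(E)}.
\]
Since $wB$ has odd order at $0$, the leading coefficient of $h$ at $0$ is $A_0$ whenever $\ord_0h$ is even. So the first factor on the right is $\varepsilon_0(h)$. In the same way the second is $\varepsilon_\infty(h)$.
\end{proof}

\begin{proposition}\label{spinbound}
For every $d$ there is an integer $e$ such that
\[
\nu'\bigl(R_d\Spin(q)(E(w))\bigr)\subset N_e(E)/E^{\times2}.
\]
\end{proposition}

\begin{proof}
Let $\gamma$ be a curve of degree at most $d$. We reparametrize it so that its end points are $\tau=0$ and $\tau=\infty$. Its image in $\SO(q)$ is a product of at most $21$ reflections, obtained by moving the images of the vectors of an orthogonal basis back to their places one at a time. So these are reflections in vectors $a_i\in V\otimes E[w,\tau]$ whose degrees in $\tau$ are at most an integer $\delta$ depending only on $d$.

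Put $h_i=q(a_i)$. Since $\gamma$ lies in the spinor group, $\prod h_i$ is a square in $E(w,\tau)$, hence in $E[w,\tau]$. At $\tau=0$, the reflection $r_{a_i}$ specializes to the reflection in the lowest $\tau$-coefficient of $a_i$. The value of $q$ on this vector is the lowest $\tau$-coefficient of $h_i$. The same holds at $\tau=\infty$ with the highest coefficients.

For a real number $\rho$, give the weights $1$ and $\rho$ to $w$ and $\tau$, and the weights $0$ and $1/2$ to $V_1$ and $V_2$. Let $\mathrm{in}_\rho$ denote the part of lowest weight. As $q$ is anisotropic over $E(w,\tau)$, we have
\[
\mathrm{in}_\rho h_i=q(\mathrm{in}_\rho a_i).
\]
If $\rho$ is irrational, it follows that $\mathrm{in}_\rho h_i$ is a monomial $c_iw^{j_i}\tau^{l_i}$ with $l_i$ even. In this case put
\[
\Theta(\rho)=\prod_{j_i\text{ even}}c_i\in E^\times/E^{\times2}.
\]
By \eqref{refl}, we have $\Theta(\rho)=\nu'(\gamma(0))$ for $\rho\gg0$ and $\Theta(\rho)=\nu'(\gamma(\infty))$ for $\rho\ll0$. The function $\Theta$ jumps only at finitely many rational numbers. We show that each jump lies in $N_{8\delta}(E)$.

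Let $\rho$ be rational and let $r$ be the integer with $\rho<r\leq\rho+1$. Substitute $\tau=w^r$ in $\mathrm{in}_\rho a_i$ and $\mathrm{in}_\rho h_i$. A monomial $w^j\tau^l$ of weight $\mu$ becomes $w^{\mu+(r-\rho)l}$, so distinct monomials of the same weight stay distinct. We get non-zero Laurent polynomials $h_i'=A_i+wB_i$ as in Lemma~\ref{edge}, whose product is a square. In each of $h'_i,A_i,B_i$ the exponents lie in an interval of length $2\delta$. So their zeros in $\Gm$ have degree at most $2\delta$.

The lowest and highest terms of $h'_i$ come from the monomials $\mathrm{in}_{\rho'}h_i$ with $\rho'$ slightly larger and slightly smaller than $\rho$. In these monomials the exponent of $\tau$ is even, so the substitution preserves the parity of the exponent of $w$. Hence the jump of $\Theta$ at $\rho$ is $\prod_i\varepsilon_0(h_i')\varepsilon_\infty(h_i')$. It lies in $N_{8\delta}(E)$ by Lemma~\ref{edge}.
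\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(3)]
Take $E=\Omega$. Given $d$, let $e$ be as in Proposition~\ref{spinbound} and let $m>e$ be a power of $2$. The image in $\Spin(q)(\Omega(w))$ of the element $g_m$ of \eqref{gm} is $R$-trivial. Its image under $\nu'$ is $\lambda_m$, which is not in $N_e(\Omega)$. So it does not lie in $R_d\Spin(q)(\Omega(w))$.
\end{proof}

\appendix

\section{Specialization of zero-cycles}\label{a:sp}

Let $E$ be any field. The \emph{Chow form} of an effective zero-cycle $\sum n_PP$ on $\PP^3_E$ is the polynomial
\[
\prod_P\Nm_{E(P)/E}(U\cdot P)^{n_P}\in E[U_1,\dots,U_4],
\]
where $U\cdot P=\sum U_iP_i$. It is defined up to a scalar. It determines the cycle, as one sees by factoring it into linear forms over an algebraic closure.

Let $z$ be an effective zero-cycle over $E(\tau)$. The closures of its points in $\PP^3\times\PP^1$ are finite and flat over $\PP^1$. Their fibres define cycles $z(0)$ and $z(\infty)$, which are additive in $z$. Norms of finite flat algebras commute with base change. So if we write the Chow form of $z$ as a polynomial in $\tau$, its lowest and highest coefficients are the Chow forms of $z(0)$ and $z(\infty)$. If $z$ is supported on a closed subscheme $T\subset\PP^3_E$, then $z(0)$ and $z(\infty)$ are rationally equivalent on $T$.

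Now let $F$ be a valued field of characteristic zero with divisible value group $\Gamma$, and let $F^h$ be its henselization. For a finite extension $L/F$ we have $L\otimes_FF^h=\prod_\fw L_\fw$. By Ostrowski's theorem, $[\wt L_\fw:\wt F]$ divides $[L_\fw:F^h]$; see \cite{EP}.

\begin{definition}\label{defsp}
For $a\in\PP^3(L)$, put
\[
\spe(L,a)=\sum_\fw\frac{[L_\fw:F^h]}{[\wt L_\fw:\wt F]}\;(\wt a_\fw)_*[\Spec\wt L_\fw]\in Z_0(\PP^3_{\wt F}),
\]
where $\wt a_\fw$ is the reduction of $a$ at $\fw$. This is an effective cycle of degree $[L:F]$.
\end{definition}

The \emph{reduction} $\wt C$ of a non-zero polynomial $C$ over $F$ is obtained by scaling it to be primitive and reducing the coefficients. It is defined up to a scalar, and it is multiplicative by Gauss's lemma.

\begin{lemma}\label{chow}
The Chow form of $\spe(L,a)$ is the reduction of $\Nm_{L/F}(U\cdot a)$.
\end{lemma}

\begin{proof}
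By multiplicativity we may assume that $F$ is henselian and $a$ is primitive. The norm is a product over the embeddings of $L$ in an algebraic closure. Reduction maps these onto the embeddings of $\wt L$ over $\wt F$, and all fibres have the same size because the Galois group acts transitively. So both polynomials are products of the conjugates of $U\cdot\wt a$, all with the same multiplicity. Both have degree $[L:F]$, so they agree.
\end{proof}

For $\rho\in\Gamma$, the \emph{Gauss valuation} $v_\rho$ on $F(\tau)$ is given by
\[
v_\rho\Bigl(\sum c_j\tau^j\Bigr)=\min_j\,(v(c_j)+j\rho).
\]
Its value group is $\Gamma$. Its residue field is $\wt F(\tau_\rho)$, where $\tau_\rho$ is the residue of $\tau/\pi$ for some $\pi\in F$ with $v(\pi)=\rho$.

\begin{proposition}\label{chain}
Let $D$ be an integral normal projective curve over $F$, let $a:D\to\PP^3$ be a morphism, and let $\tau\in F(D)$ be transcendental over $F$. Let $T\subset\PP^3_{\wt F}$ be closed. For $\rho\in\Gamma$, let $z_\rho$ be the cycle $\spe(F(D),a)$ relative to $(F(\tau),v_\rho)$. Suppose that every $z_\rho$ is supported on $T$ modulo $2$. Then
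\[
\sum_{P\in D}\ord_P(\tau)\,\spe(F(P),a(P))
\]
is supported on $T$ modulo $2$, and its class in $\CH_0(T)/2$ is zero.
\end{proposition}

\begin{proof}
After scaling by an element of $F(\tau)^\times$, write
\[
\Nm_{F(D)/F(\tau)}(U\cdot a)=\sum_{j=0}^nC_j(U)\,\tau^j,\qquad C_0\neq0,\quad C_n\neq0.
\]
Then $C_0$ and $C_n$ are the Chow forms of the images under $a$ of the divisors of zeros and of poles of $\tau$. By Lemma~\ref{chow}, the cycle in the statement is the difference of the cycles with Chow forms $\wt C_0$ and $\wt C_n$.

Let $v(C_j)$ be the least valuation of a coefficient of $C_j$. Let $0=j_0<\dots<j_r=n$ be the vertices of the Newton polygon of the points $(j,v(C_j))$. Fix $i\geq1$. As $\Gamma$ is divisible, there is $\rho\in\Gamma$ such that $j_{i-1}$ and $j_i$ are the least and the greatest index at which $v(C_j)+j\rho$ is minimal. By Lemma~\ref{chow}, the Chow form of $z_\rho$ is a polynomial in $\tau_\rho$ with extreme coefficients $\wt C_{j_{i-1}}$ and $\wt C_{j_i}$. These are therefore the Chow forms of $z_\rho(0)$ and $z_\rho(\infty)$.

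By assumption $z_\rho=z'+2z''$, with $z',z''$ effective and $z'$ supported on $T$. So
\[
z_\rho(0)-z_\rho(\infty)\equiv z'(0)-z'(\infty)\pmod2,
\]
and the right side is rationally equivalent to zero on $T$. Summing over $i$ proves the proposition.
\end{proof}

\section{Zero-cycles on K3 surfaces}\label{a:K3}

In this appendix all varieties are smooth, projective and connected over $\kappa$. We use the results of Chatzistamatiou and R\"ulling in the following form.

\begin{theorem}[{\cite{CR}}]\label{action}
Every $z\in\CH_0(V_{\kappa(Y)})$ induces a graded $\kappa$-linear map $z^*:H^*(V,\Oh_V)\to H^*(Y,\Oh_Y)$. It is additive in $z$ and has the following properties.
\begin{enumerate}
\item For a morphism $f:V\to V'$ we have $(f_*z)^*=z^*\circ f^*$.
\item For $z_i\in\CH_0((V_i)_{\kappa(Y)})$ we have $(z_1\times z_2)^*(a_1\otimes a_2)=z_1^*a_1\cdot z_2^*a_2$.
\item Let $Z\subset Y'\times V$ be finite and flat over $Y'$, with generic fibre $z$. For $f\in Y'(\kappa(Y))$ we have $[Z_f]^*=f^*\circ z^*$. If $f$ comes from a morphism $Y\to Y'$, then $f^*$ is the usual pullback.
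\item Let $\pi:V\dashrightarrow Y$ be a dominant separable rational map between varieties of dimension $n$, with generic fibre $z$. Then $z^*$ in degree $n$ is Serre dual to $\pi^*:H^0(Y,\Omega^n_Y)\to H^0(V,\Omega^n_V)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By \cite[Theorem 3.1.8]{CR}, Chow correspondences act on Hodge cohomology, compatibly with composition and products, and graphs of morphisms act by pullback. By \cite[Proposition 3.2.2]{CR}, a cycle on $Y\times V$ which does not dominate $Y$ induces zero on $H^*(V,\Oh_V)\to H^*(Y,\Oh_Y)$. The group $\CH_0(V_{\kappa(Y)})$ is the quotient of $\CH_{\dim Y}(Y\times V)$ by such cycles. This defines $z^*$.

Properties (1)--(3) come from identities between correspondences, which it suffices to check over the generic point of $Y$. For (4), a correspondence and its transpose are adjoint for the Serre pairing, by the projection formula. The closure of the graph of $\pi$ acts on global forms by $\pi^*$, as one sees over the open set where $\pi$ is a morphism.
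\end{proof}

If $f\in V(\kappa(Y))$ is a rational point, then $f\times f$ is the image of $f$ under the diagonal. So $f^*$ is a ring homomorphism by (1) and (2).

The second part of the next proposition is an analogue of the fact that the $m$-th symmetric power of the $2$-sphere is complex projective $m$-space.

\begin{proposition}\label{height}
\begin{enumerate}
\item Let $V$ be a surface, $u\in H^2(V,\Oh_V)$, and $Q$ a closed point of degree $e$ of $V_{\kappa(Y)}$. Then $(Q^*u)^{e+1}=0$.
\item Let $S$ be the surface of Lemma~\ref{surface} and $u\in H^2(S,\Oh_S)$ a non-zero class. Let $z_m$ be the generic fibre of the universal subscheme over $\Hilb^m(S)$. Then $(z_m^*u)^m\neq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The scheme $\Hilb^e(V)$ is a variety of dimension $2e$ \cite{Fo}, and $Q$ defines a point $f$ of it over $\kappa(Y)$. By Theorem~\ref{action}(3), we have $Q^*u=f^*a$ for some $a\in H^2(\Hilb^e(V),\Oh)$. Now $a^{e+1}=0$ for dimension reasons, and $f^*$ is a ring homomorphism.

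(2) Put $Y=\Hilb^m(S)$. By Theorem~\ref{action}(2),
\[
(z_m^*u)^m=(z_m^{\times m})^*(u^{\otimes m}),
\]
where $u^{\otimes m}$ generates $H^{2m}(S^m,\Oh)$. The natural rational map $\pi:S^m\dashrightarrow Y$ is generically the quotient by a free action of the symmetric group, so it is separable. The cycle $z_m^{\times m}$ is the sum of the generic fibre of $\pi$ and of points on the partial diagonals of $S^m$. Each partial diagonal is isomorphic to $S^{m-1}$, and $H^{2m}(S^{m-1},\Oh)=0$. So these points kill $u^{\otimes m}$, by Theorem~\ref{action}(1).

By Theorem~\ref{action}(4), it remains to show that
\[
\pi^*:H^0(Y,\Omega_Y^{2m})\longrightarrow H^0(S^m,\Omega^{2m}_{S^m})
\]
is non-zero. This map is injective, because $\pi$ is separable. The variety $Y$ is the special fibre of the smooth projective scheme $\Hilb^m(\Sh/O)$. The generic fibre is the Hilbert scheme of a K3 surface in characteristic zero, which has trivial canonical bundle \cite{Be}. By upper semicontinuity, $H^0(Y,\Omega_Y^{2m})\neq0$.
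\end{proof}

\end{document}
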